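# Picard numbers in a family of hyperkähler manifolds: the fine structure of the jumping locus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the scaling limit of the jumping locus of the Picard number in a one-dimensional family of hyperkähler manifolds with linearly independent periods. The limit is an explicit point process attached to a random lattice. We deduce equidistribution down to the optimal scale, show that the jumping points with their heights determine the periods, and give applications for Mordell–Weil groups.

## §0. Introduction

The Néron–Severi group is cut out of the integral cohomology by transcendental equations, and it may change at a dense set of points of a family. For hyperkähler manifolds this always happens. Sharpening a result of [BKPS] on complete families, K. Oguiso proved:

**Theorem ([Og]).** *In a non-trivial family of hyperkähler manifolds over a disk, the points where the Picard number exceeds its minimum form a dense countable set $\mathcal S$.*

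His proof perturbs a real class to a rational one, whose size is not controlled. Later Tayou [Ta] showed, over quasi-projective curves, that the points where a class of given large square becomes algebraic equidistribute for the curvature of the Hodge bundle. Tayou and Tholozan [TT] extended this to general Hodge loci. These theorems count jumping points in a *fixed* open set.

The aim of this note is to describe $\mathcal S$ at the scale of the distance between neighbouring points. The idea is to stretch the cohomology lattice along the period plane. The jumping points near $t$ then become the short vectors of a lattice depending on $t$, and we show that this lattice is asymptotically random.

Recall that a hyperkähler manifold carries a holomorphic symplectic form $\omega$, unique up to a scalar. Its second cohomology has an integral bilinear form with $(\omega,\omega)=0$ and $(\omega,\bar\omega)>0$, and the local Torelli theorem holds [Be1].

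Let $f:\mathcal X\to\Delta$ be a non-trivial family, with $\omega_t$ holomorphic in $t$. Let $NS_0$ be the group of integral classes which are of type $(1,1)$ on every fibre. Put
$$\Lambda:=H^2(\mathcal X_t,\mathbb Z)/NS_0,\qquad n:=\operatorname{rank}\Lambda,\qquad V:=\Lambda\otimes\mathbb R .$$
Then $n\ge3$ by [Og, Claim 1]. Each $v\in V\otimes\mathbb C$ has a period $p_v(t):=(v,\omega_t)$. The subspace $H_t:=\{v\in V\mid p_v(t)=0\}$ has codimension two, and $t\in\mathcal S$ if and only if $\Lambda\cap H_t\ne0$.

We call $f$ **full** if $p_v\not\equiv0$ for every non-zero $v\in V\otimes\mathbb C$. This holds for every non-isotrivial algebraic family with $n\neq4$ whose generic transcendental Hodge structure has only scalar endomorphisms (Remark (1.1)).

Choose Euclidean norms $|\cdot|_t$ on $V$, continuous in $t$, and set
$$h(t):=\min\{|v|_t \mid 0\ne v\in\Lambda\cap H_t\},\qquad \mathcal S(R):=\{t\in\mathcal S\mid h(t)\le R\}.$$
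For a projective family we identify $V$ with $NS_0^\perp\otimes\mathbb R$ and take $|v|_t^2=-(v,v)$ on $H_t$. Where the Picard number jumps by one, we then have $h(t)^2=|\operatorname{disc}NS(\mathcal X_t)/\operatorname{disc}NS_0|$.

Normalize the measure on $V$ so that $\Lambda$ has covolume one. The isomorphism $V/H_t\simeq\mathbb C$ given by the period then determines a measure $dw$ on $H_t$. Put
$$\kappa(t):=\frac1{2\zeta(n)}\int_{w\in H_t,\ |w|_t\le1}|p_w'(t)|^2\,dw .$$
Let $\mathcal L$ be the space of lattices of covolume one in $V$, with its $SL(V)$-invariant probability measure $\mu$. Write $w(v)$ for the orthogonal projection of $v$ to $H_t$. For $L\in\mathcal L$ define
$$\Pi_t(L):=\Big\{-\frac{p_v(t)}{p'_{w(v)}(t)}\ \Big|\ v\in L,\ |w(v)|_t\le1,\ p'_{w(v)}(t)\ne0\Big\}\subset\mathbb C .$$
Below, $U$ is a relatively compact disk in $\Delta$, and $|E|$ denotes the Lebesgue measure of a set $E$.

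**Main Theorem.** *Let $f$ be full, and choose $t\in U$ uniformly at random. As $R\to\infty$, the set $R^{n/2}(\mathcal S(R)-t)$ converges in law to $\Pi_t(L)$, where $L$ is a random lattice independent of $t$. More precisely, for bounded Borel sets $E_1,\dots,E_k\subset\mathbb C$ with null boundary and integers $m_j\ge0$,*
$$\lim_{R\to\infty}\big|\{t\in U\mid \#(\mathcal S(R)\cap(t+R^{-n/2}E_j))=m_j\ \forall j\}\big|
=\int_U\mu\{L\mid\#(\Pi_t(L)\cap E_j)=m_j\ \forall j\}\,dt .$$
*For fixed $t$, the mean and the variance of $\#(\Pi_t(L)\cap E)$ both equal $\kappa(t)|E|$.*

**Example.** (1) For the family $\mathrm{Km}(E_t\times E_t)$, where $E_t$ is the elliptic curve of period $t$, the periods are $1,t,t^2$. The jumping points are the imaginary quadratic numbers. The Theorem gives the local statistics of those with $|\mathrm{disc}|\le D$, at the scale $D^{-3/4}$.

(2) A Lefschetz pencil of quartic surfaces is full, with $n=21$. If $l$ is the hyperplane class, then $4|v|_t^2=(l,v)^2-4(v,v)$ for an algebraic class $v$. The Theorem describes the members having a new class of discriminant at most $D$, at the scale $D^{-21/4}$. ∎

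Although mean and variance agree, the limit is not a Poisson process when $n\geq 4$ (Remark (1.2)). The Main Theorem identifies the scale at which equidistribution begins:

**Corollary.** *Let $f$ be full. Then $\#(\mathcal S(R)\cap U)\sim R^n\int_U\kappa$. If $r\to0$ and $rR^{n/2}\to\infty$, then*
$$\frac{\#\{s\in\mathcal S(R)\mid|s-t|<r\}}{\pi r^2R^n}\longrightarrow\kappa(t)\quad\text{in }L^1(U).$$
*This fails for $r=KR^{-n/2}$, whatever the constant $K$.*

In Section 2 we compare two full families with $n\ge5$. Either their periods agree up to a rational change of basis, or their jumping loci are asymptotically independent. In Section 3 we treat Jacobian K3 surfaces and extend the limit theorem to arbitrary $h^{2,0}$. This covers Jacobian surfaces of Kodaira dimension one, a case raised in [Og, §2], and surfaces in $\mathbb P^3$.

The use of random lattices for fine statistics is due to Elkies–McMullen [EM] and Marklof–Strömbergsson [MSt]. Equidistribution of expanding translates of curves was developed by Shah [Sh2] and Yang [Ya], and Claims 2 and 3 below follow their method. Holomorphy of the periods enters in Claim 1, where it removes all the algebraic obstructions to that method.

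We do not treat families with real or complex multiplication. We also count all discriminants up to a bound, whereas [Ta] treats each one separately. It would be interesting to know the local statistics of a single Noether–Lefschetz divisor.

## §1. Proof of the Main Theorem and the Corollary

We use three known results.

**(A)** ([KM, Proposition 3.4, Theorem 5.2]) Let $\mathcal F$ be a finite-dimensional space of real analytic functions near a point of $\mathbb R^d$. There are a neighbourhood $O$ of the point and $C,\alpha>0$ such that
$$|\{t\in B\mid|\psi(t)|<\delta\sup\nolimits_B|\psi|\}|\le C\delta^\alpha|B| \tag{1}$$
for all $\psi\in\mathcal F$, $\delta>0$ and balls $B\subset O$. After changing $C$, this also holds for norms of vectors of a fixed dimension with entries in $\mathcal F$, and for maxima of such norms.

Suppose moreover that $3^nB\subset O$, that all minors of $\varphi:O\to SL_n(\mathbb R)$ lie in $\mathcal F$, and that $\sup_B|\varphi(t)\xi|\ge c>0$ for all non-zero $\xi\in\bigwedge^k\mathbb Z^n$ and all $k$. Then $\varphi(t)\mathbb Z^n$ has a non-zero vector shorter than $\delta$ for a proportion at most $C'\delta^\alpha$ of the $t\in B$. Here $C'$ depends only on $C,\alpha,c,d,n$.

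**(B)** ([Ra], [DM], [MS, Theorem 2.2, Proposition 3.2], [Sh1, Proposition 3.2]) Let $G$ be a product of groups $SL_m(\mathbb R)$, let $\Gamma=G(\mathbb Z)$, and let $u$ be a non-trivial unipotent one-parameter subgroup.

Consider the closed connected subgroups $F$ such that $F\cap\Gamma$ is a lattice in $F$ and some unipotent one-parameter subgroup of $F$ acts ergodically on $F/(F\cap\Gamma)$. There are countably many, and their Lie algebras are defined over $\mathbb Q$. Put $T(F):=\{g\mid g^{-1}u(\mathbb R)g\subset F\}$. Let $Z(F)\subset G/\Gamma$ be the image of $T(F)$ minus the images of all $T(F')$ with $F'\subsetneq F$. Then:

1. Every $u$-invariant probability measure is carried by the union of the $Z(F)$. On $Z(F)$, almost every ergodic component is the invariant measure on an orbit $gF\Gamma/\Gamma$.
2. Let $\xi_F\in\bigwedge^{\dim F}\operatorname{Lie}G$ be an integral vector representing $\operatorname{Lie}F$, and let $\mathcal A$ be the span of $T(F)\xi_F$. Call the elements of $g\Gamma\xi_F$ the *representatives* of $g\Gamma$. For compact sets $K\subset Z(F)$ and $D\subset\mathcal A$, there are neighbourhoods $\mathcal O$ of $K$ and $\Phi$ of $D$ such that each point of $\mathcal O$ has, up to sign, at most one representative in $\Phi$.

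**(C)** ([Ro], [Sc]) Let $1\le k<n$ and let $\psi\ge0$ be a Borel function on $V^k$. The $\mu$-average of the sum of $\psi$ over linearly independent $k$-tuples in $L$ equals $\int_{V^k}\psi$. By Möbius inversion, restricting to tuples of primitive vectors multiplies this by $\zeta(n)^{-k}$.

Identify $\Lambda$ with $\mathbb Z^n$. Let $A_R(t)\in SL(V)$ be multiplication by $R^{-1}$ on $H_t$ and by $R^{n/2-1}$ on its orthogonal complement. The stretched lattice is
$$L_R(t):=A_R(t)\Lambda .$$

**Claim 1.** *Let $\xi$ be a vector in a finite-dimensional representation of $SL(V)$. Suppose that $A_R(t)\xi$ stays bounded as $R\to\infty$, for each $t$ in some disk. Then $\xi$ is invariant.*

*Proof.* We complexify. A basis $x_1,\dots,x_n$ of $V_{\mathbb C}^*$ determines a diagonal torus. Let $\lambda_k$ be its rational cocharacter with weight $1-1/n$ on the $k$-th coordinate and $-1/n$ on the others. Thus $\sum\lambda_k=0$.

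Call the line $\langle x_1\rangle$ *good* if every weight $\chi$ occurring in $\xi$ satisfies $\chi(\lambda_1)\le0$. Call the plane $\langle x_1,x_2\rangle$ *good* if every such weight satisfies $\chi(\lambda_1+\lambda_2)\le0$. The sum of the non-positive weight spaces is stable under the corresponding parabolic subgroup. So these conditions depend only on the line or the plane, and they are Zariski closed.

Regard $p(t)$ as an element of $V^*_{\mathbb C}$. By assumption $\langle p(t),\overline{p(t)}\rangle$ is good for $t$ in a disk. The equations expressing that $\langle p(t),\overline{p(s)}\rangle$ is good are holomorphic in $t$ and antiholomorphic in $s$. They hold on an open part of the diagonal, hence identically.

Put $P:=p(\Delta)$. We have shown that $\langle x,y\rangle$ is good for all independent $x\in P$ and $y\in\bar P$. By fullness, each of $P$ and $\bar P$ spans $V_{\mathbb C}^*$.

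Given $x_1\in P$, complete it to a basis by elements $x_2,\dots,x_n$ of $\bar P$. All the planes $\langle x_1,x_j\rangle$ are good, and
$$\sum_{j=2}^n(\lambda_1+\lambda_j)=(n-2)\lambda_1 .$$
Since $n\ge3$, the line $\langle x_1\rangle$ is good.

Now take any basis contained in $P$. Every weight of $\xi$ is non-positive on each $\lambda_k$, and therefore vanishes. So $\xi$ is fixed by the torus of this basis.

A hyperplane contains $p(t)$ only for a discrete set of $t$. We may thus choose $x_0,\dots,x_n\in P$, any $n$ of which form a basis. The Lie algebra of the stabilizer of $\xi$ contains the Cartan subalgebra of $x_1,\dots,x_n$, so it is the sum of this subalgebra and some root spaces. For each $k\geq 1$ it also contains the traceless part of the projection onto $x_0$ along the $x_j$ with $j\ne0,k$. This matrix has a non-zero $(i,k)$ entry for every $i\ne k$. Hence all root spaces occur. ∎

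We next choose convenient frames. The map $H_t\to\mathbb C$, $w\mapsto p_w'(t)$, vanishes only if $\omega_t'\in\langle\omega_t,\bar\omega_t\rangle$. Since $(\omega'_t,\omega_t)=0$, this means that the period map is ramified at $t$. So $\kappa>0$ off a discrete set. Off a closed null set, the real rank of this map is positive and locally constant. We work near a point outside that set.

Write matrices in blocks for $\mathbb R^n=\mathbb R^2\oplus\mathbb R^{n-2}$, and put $x=\operatorname{Re}t$. There is a real analytic $g(t)\in SL_n(\mathbb R)$ such that

- $g(t)H_t=0\oplus\mathbb R^{n-2}$;
- the upper right block of $(\partial_xg)g^{-1}$ is a constant matrix $M\ne0$.

Indeed, start with any analytic frame whose first component is $v\mapsto p_v(t)$. The block in question represents $w\mapsto p'_w(t)$. It has constant rank, so an analytic block diagonal change of frame makes it constant. A scalar factor and a constant change of sign then normalize the determinant.

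Put $a_R:=\operatorname{diag}(R^{n/2-1},R^{-1})$, $\varphi_R(t):=a_Rg(t)$ and $\varepsilon:=R^{-n/2}$. Conjugation by $a_R$ multiplies the upper right block by $\varepsilon^{-1}$ and the lower left block by $\varepsilon$. Taylor's formula therefore gives, for real $y$ and locally uniformly in $t$,
$$\varphi_R(t+\varepsilon y)\varphi_R(t)^{-1}\longrightarrow u(y):=\begin{pmatrix}1&yM\\0&1\end{pmatrix}. \tag{2}$$

We also have $gA_Rg^{-1}=ba_Rb^{-1}$ for a continuous block lower unipotent matrix $b(t)$. Hence, locally uniformly,
$$A_R(t)\varphi_R(t)^{-1}\longrightarrow g(t)^{-1}b(t). \tag{3}$$

Fix a small disk $B$ and a representation of $SL_n(\mathbb R)$. Let $\xi^0$ denote the invariant component of a vector $\xi$, and let $\pi^+$ be the projection to the positive weight spaces of $a_R$. By Claim 1 and (3), the expression $|\xi^0|+\sup_B|\pi^+g(t)\xi|$ is a norm. Consequently, for some $c>0$ and all $R\geq1$,
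$$\sup_B|\varphi_R(t)\xi|\ge c|\xi|,\qquad\text{and}\qquad\sup_B|\varphi_R(t)\xi|\to\infty\ \text{ unless $\xi$ is invariant.} \tag{4}$$

We state the next claim in a form that can be used again later.

**Claim 2.** *Let $G,\Gamma,u,F$ be as in* (B). *Let $g$ be a real analytic map to $G$ defined near a point of $\mathbb R^d$, and let $B$ be a sufficiently small ball near that point. Put $\varphi_i=a_ig$ with $a_i\in G$. Suppose that the laws of $\varphi_i(t)\Gamma$, $t\in B$, converge to a probability measure $\nu$ with $\nu(Z(F))>0$. Then there are $\xi_i\in\Gamma\xi_F$ such that $\sup_B|\varphi_i(t)\xi_i|$ is bounded.*

*Proof.* We take $B$ so small that (1) holds on $3B$ for the span of the matrix coefficients of $g$ in the exterior powers of $\operatorname{Lie}G$.

Choose a compact set $\tilde K\subset T(F)$ whose image $K$ lies in $Z(F)$ and has $\nu(K)>0$. Choose $\rho$ larger than the norms of the vectors in $\tilde K\xi_F$. Let $Q$ be large, and apply (B2) to $K$ and the closed ball $D\subset\mathcal A$ of radius $Q\rho$.

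Write $\xi=\xi'+\xi''$ with $\xi'\in\mathcal A$ and $\xi''\in\mathcal A^\perp$. We may assume that $\Phi$ is the open unit ball of a norm
$$\|\xi\|=\max(|\xi'|/Q\rho,\ |\xi''|/\delta).$$
Shrinking the open set $\mathcal O$, we may also assume that each of its points has a representative with $\|\xi\|<1/Q$.

Put $J_i:=\{t\in B\mid\varphi_i(t)\Gamma\in\mathcal O\}$. Then $|J_i|\ge\frac12\nu(K)|B|$ for large $i$. For $t\in J_i$, choose $\xi_t\in\Gamma\xi_F$ with $\|\varphi_i(t)\xi_t\|<1/Q$. If $\varphi_i(B)\xi_t\subset\Phi$ for some $t$, we take $\xi_i=\xi_t$.

Suppose there is no such $t$. Let $B_t\subset3B$ be the largest open ball centred at $t$ on which $\|\varphi_i\xi_t\|<1$. The supremum of this function on $B_t$ is $1$. By the uniqueness in (B2), the function is less than $1/Q$ on $J_i\cap B_t$. So (1) gives
$$|J_i\cap B_t|\le CQ^{-\alpha}|B_t|,$$
with $C,\alpha$ independent of $Q,\delta,i$. The Besicovitch covering theorem now yields $|J_i|\le C''Q^{-\alpha}|B|$. For large $Q$ this is a contradiction. ∎

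**Claim 3.** *The law of $(t,L_R(t))$ on $U\times\mathcal L$ converges to the product of the normalized Lebesgue measure and $\mu$.*

*Proof.* By (3) and the Vitali covering theorem, it suffices to show that $\varphi_R(t)\mathbb Z^n$, $t\in B$, equidistributes for every sufficiently small disk $B$ as above.

By (4) and (A), these laws are tight. Let $\nu$ be their limit along a sequence $R_i\to\infty$. Translation by $\varepsilon y$ changes $B$ by a set of measure tending to zero. So (2) shows that $\nu$ is $u$-invariant.

Suppose that $\nu(Z(F))>0$, and take $\xi_i$ as in Claim 2. By (4) the $\xi_i$ are bounded. They are integral, so we may assume that they are constant. By (4) again, this constant vector is invariant. Thus $F$ is normal in $SL_n(\mathbb R)$. It contains a conjugate of $u$, so it is the whole group. Now (B1) gives $\nu=\mu$. ∎

Let $\kappa(t)>0$, and write $z(v):=-p_v(t)/p'_{w(v)}(t)$. Call $L$ *general* for $t$ if the following hold:

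- every non-zero $v\in L$ satisfies $p'_{w(v)}(t)\ne0$ and $|w(v)|_t\ne1$;
- $z(v)\ne z(v')$ whenever $v,v'\in L$ are linearly independent.

The excluded vectors and pairs form null sets. So almost every $L$ is general, by (C) for $k=1,2$.

**Claim 4.** *Suppose that $R_i\to\infty$, $t_i\to t$ and $L_{R_i}(t_i)\to L$, with $L$ general for $t$. Let $E$ be a bounded set whose boundary avoids $\Pi_t(L)$. Then for large $i$ the points of $R_i^{n/2}(\mathcal S(R_i)-t_i)\cap E$ correspond bijectively to those of $\Pi_t(L)\cap E$, and converge to them.*

*Proof.* Put $\varepsilon_i=R_i^{-n/2}$. Let $e_i\in\Lambda$ be such that $v_i:=A_{R_i}(t_i)e_i$ tends to a non-zero $v\in L$. Then $e_i/R_i\to w(v)$, and
$$R_i^{n/2-1}p_{e_i}(t_i+\varepsilon_iz)
=p_{v_i}(t_i)+\frac{p_{e_i/R_i}(t_i+\varepsilon_iz)-p_{e_i/R_i}(t_i)}{\varepsilon_i}
\longrightarrow p_v(t)+p'_{w(v)}(t)z \tag{5}$$
locally uniformly in $z$. By Hurwitz's theorem, in any fixed large disk the left side eventually has exactly one zero $z_i$, and $z_i\to z(v)$. At $s_i=t_i+\varepsilon_iz_i$ we have $|e_i|_{s_i}/R_i\to|w(v)|_t$. So for large $i$ the condition $|e_i|_{s_i}\le R_i$ is equivalent to $|w(v)|_t<1$.

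Conversely, let $s\in\mathcal S(R_i)\cap(t_i+\varepsilon_iE)$, and let $e\ne0$ be a class with $p_e(s)=0$ and $|e|_s\le R_i$. Then $|p_e(t_i)|=O(R_i\varepsilon_i)$. Hence $A_{R_i}(t_i)e$ lies in a fixed compact set. It therefore belongs to one of finitely many sequences $v_i$ of the above kind.

Finally, proportional classes have the same zeros, while independent vectors of $L$ give different limits. ∎

*Proof of the Main Theorem.* By Skorokhod's representation theorem, along any sequence $R_i\to\infty$ we may realize the convergence in Claim 3 as almost sure convergence. Almost surely $\kappa(t)>0$ and $L$ is general for $t$. By (C), almost surely $\Pi_t(L)$ avoids the boundaries of the $E_j$. The first assertion now follows from Claim 4.

If $\kappa(t)=0$, then $\Pi_t(L)$ is empty. Otherwise, for general $L$, the number $Y:=\#(\Pi_t(L)\cap E)$ is half the number of primitive vectors of $L$ in
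$$\{v\mid|w(v)|_t\le1,\ p_v(t)\in-p'_{w(v)}(t)E\}.$$
This set has volume $2\zeta(n)\kappa(t)|E|$. By (C), the mean of $Y$ is $\kappa(t)|E|$ and the mean of $Y(Y-1)$ is $(\kappa(t)|E|)^2$. This gives the variance. Q.E.D.

*Proof of the Corollary.* We first prove that
$$\limsup R^{-n}\#(\mathcal S(R)\cap\bar U)\le\int_U\kappa. \tag{6}$$
For $0\ne v\in V$, let $m(v)$ be the number of zeros $s\in\bar U$ of $p_v$ with $|v|_s\le1$, counted with multiplicity. By fullness, Hurwitz's theorem and compactness of the unit sphere, $m$ is bounded and upper semicontinuous. Its support is bounded.

Primitive vectors are equidistributed with density $\zeta(n)^{-1}$, and each point of $\mathcal S(R)$ comes from at least two of them. So the left side of (6) is at most $(2\zeta(n))^{-1}\int_Vm$.

The projection from $\{(s,w)\mid w\in H_s\}$ to $V$ has Jacobian $|p_w'(s)|^2$. Multiple zeros occur only over its critical values, which form a null set. The area formula now gives (6).

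Fix $K>0$, and let $Y_R(t)$ be the number of points of $\mathcal S(R)$ within distance $\eta:=KR^{-n/2}$ of $t$. Fubini's theorem and (6), applied to slightly larger disks, give
$$\limsup\int_UY_R\le\pi K^2\int_U\kappa .$$
The right side is the corresponding integral for the limit law. As $Y_R\ge0$, it follows that the integrals converge and that **the $Y_R$ are uniformly integrable** as $R\to\infty$. Fubini's theorem on slightly smaller disks then gives the lower bound matching (6).

Put $F_R:=Y_R/\pi K^2$. Uniform integrability, the variance formula and the Cauchy–Schwarz inequality give
$$\limsup_{R\to\infty}\int_U|F_R-\kappa|\le\frac1{K\sqrt\pi}\int_U\sqrt\kappa. \tag{7}$$
For $r>\eta$ we have
$$\int_{|s-t|<r-\eta}F_R(s)\,ds\ \le\ R^{-n}\#\{s\in\mathcal S(R)\mid|s-t|<r\}\ \le\int_{|s-t|<r+\eta}F_R(s)\,ds .$$
Divide by $\pi r^2$, and note that $\eta/r\to0$. Averaging over disks does not increase $L^1$ norms, and $\kappa$ is continuous. So (7), on a slightly larger disk, bounds the limit superior of the $L^1$ error by $O(1/K)$. Since $K$ is arbitrary, the convergence follows.

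For $r=KR^{-n/2}$, the limit law has positive variance for almost every $t$, so the convergence fails. ∎

**Remark (1.1).** Consider a non-isotrivial projective family over an algebraic curve. If the generic transcendental Hodge structure has only scalar endomorphisms, its Hodge group is $SO(V)$ [Za]. The connected algebraic monodromy group is a non-trivial normal subgroup of it [An], and so equals $SO(V)$ when $n\ne4$. The subspace $\{v\in V_{\mathbb C}\mid p_v\equiv0\}$ is proper and monodromy invariant. Hence it is zero, and the family is full.

**Remark (1.2).** Let $n\ge4$, $\kappa(t)>0$, and let $E$ be a disk. By (C), linearly independent triples contribute exactly $(\kappa(t)|E|)^3$ to the mean of $Y(Y-1)(Y-2)$. This is already the Poisson value. Triples $v,v',v+v'$, with $v,v'$ part of a basis and both close to a fixed short vector $v_0$ with $z(v_0)\in E$, contribute on a non-empty open set of lattices. So $Y$ is not Poisson distributed.

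## §2. Applications for pairs of families

Let $f$ and $\tilde f$ be two full families over $\Delta$. We mark the data of $\tilde f$ with a tilde. Call the families *isogenous* if there are an isomorphism $\beta:\Lambda_{\mathbb Q}\to\tilde\Lambda_{\mathbb Q}$ and a nowhere vanishing function $\lambda$ with $\tilde p_{\beta v}=\lambda p_v$ for all $v$. Isogenous families have the same jumping points, with locally comparable heights. The converse holds in a strong form.

**Theorem (2.1).** *Suppose that $n,\tilde n\ge5$ and that the families are not isogenous. Fix $c>0$ and put $\tilde R=cR^{n/\tilde n}$. Then the two rescaled jumping loci converge jointly in law to $(\Pi_t(L),\tilde\Pi_t(\tilde L))$, with $t,L,\tilde L$ independent. Moreover,*
$$\#(\mathcal S(R)\cap\tilde{\mathcal S}(\tilde R)\cap U)=o(R^n).$$

Both loci have of the order of $R^n$ points in $U$. So a positive proportion of common points, in a single disk, forces the families to be isogenous.

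*Proof.* Work on a small disk $B$ with frames $g,\tilde g$ as in Section 1. Put $G=SL_n(\mathbb R)\times SL_{\tilde n}(\mathbb R)$. Let $\nu$ be a limit, along a sequence $R_i$, of the laws of $(\varphi_R(t),\tilde\varphi_{\tilde R}(t))\Gamma$.

The two scales $R^{-n/2}$ and $\tilde R^{-\tilde n/2}$ have a constant ratio. By (2), $\nu$ is therefore invariant under a unipotent one-parameter group which is non-trivial in both factors.

The marginals of $\nu$ are the invariant measures, and these are ergodic by Moore's theorem. Hence almost every ergodic component of $\nu$ has the same marginals. By (B1), every $F$ with $\nu(Z(F))>0$ then projects onto both factors.

Suppose that such an $F$ is not $G$. By Goursat's lemma, its Lie algebra is the graph of an isomorphism $\mathfrak{sl}_n\to\mathfrak{sl}_{\tilde n}$ defined over $\mathbb Q$. Thus $n=\tilde n$, and the isomorphism is
$$X\mapsto\beta X\beta^{-1}\quad\text{or}\quad X\mapsto-\beta X^{T}\beta^{-1},\qquad\beta\in GL_n(\mathbb Q).$$
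An element $(g_1,g_2)\in G$ replaces $\beta$ by $g_2\beta g_1^{-1}$ in the first case and by $g_2\beta g_1^T$ in the second.

Up to a fixed scalar, the isomorphism is the component of $\xi_F$ in
$$\textstyle\bigwedge^{n^2-2}\mathfrak{sl}_n\otimes\mathfrak{sl}_n\simeq\operatorname{Hom}(\mathfrak{sl}_n,\mathfrak{sl}_n),$$
and the same holds for all $G$-translates of $\xi_F$. When $|\det\beta|$ is fixed, a bound for the isomorphism gives a bound for $\beta$. So Claim 2 provides rational matrices $\beta_i$, with bounded denominators and fixed non-zero determinant, such that
$$a_{cR_i}\big(\tilde g\beta_ig^{-1}\big)a_{R_i}^{-1}\qquad\text{or}\qquad a_{cR_i}\big(\tilde g\beta_ig^{T}\big)a_{R_i}$$
is bounded uniformly on $B$.

In either case, the supremum over $B$ of the first block row of the bracket is a norm in $\beta_i$, because $\bigcap_{t\in B}\tilde H_t=0$.

In the second case that row is multiplied by at least a constant times $R_i^{n/2-2}$. Since $n\ge5$, this forces $\beta_i\to0$, which is impossible.

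In the first case that row is multiplied by at least a constant. So the $\beta_i$ are bounded, and we may assume that $\beta_i=\beta$ is constant. The upper right block is multiplied by a constant times $R_i^{n/2}$, so it vanishes. This means that $\beta H_t=\tilde H_t$ on $B$.

There are then smooth functions $\lambda,\sigma$ on $B$ with $\tilde p_{\beta v}=\lambda p_v+\sigma\overline{p_v}$ for all $v\in V$. Apply $\partial/\partial\bar t$ and evaluate at $t$ for $v\in H_t$. We get $\sigma(t)\overline{p_v'(t)}=0$, whence $\sigma=0$. By analytic continuation the families are isogenous, contrary to our assumption.

Therefore $\nu$ is the product measure. The joint convergence follows from (3) and Claim 4 as before.

A given point belongs to $\Pi_t(L)$ with probability zero. By independence, the two limit sets, put on the same scale, are almost surely disjoint. By Claim 4, the number of common points within distance $R^{-n/2}$ of $t$ tends to zero in measure. It is dominated by the uniformly integrable function $Y_R$ with $K=1$. Integrating over a disk slightly larger than $U$ gives the last assertion. ∎

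## §3. Applications for Jacobian surfaces

Let $f$ be a family of Jacobian K3 surfaces, as in [Og, §2]. Write $MW_t$ for the Mordell–Weil group of $\mathcal X_t$, with Shioda's height pairing [Sd]. Let $MW_{\rm gen}$ be the image of $NS_0$ in it. For $P\in MW_t$, let $P^\perp$ be the component of $P$ orthogonal to $MW_{\rm gen}$.

**Proposition (3.1).** *Outside a fixed discrete subset of $\Delta$, the set $\mathcal S(R)$ consists of the $t$ for which some $P\in MW_t$ satisfies $0<\langle P^\perp,P^\perp\rangle\le R^2$. If $f$ is full, the Main Theorem and the Corollary therefore hold for the jumps of the Mordell–Weil rank, ordered by canonical height.*

*Proof.* A component of a reducible fibre which misses the zero section is a $(-2)$-class orthogonal to the fibre and to the zero section. If it is not in $NS_0$, then $t$ lies in the discrete set $\mathcal S(\sqrt2)$.

For all other $t$, the trivial lattice $\mathrm{Triv}_t$, generated by the zero section and the fibre components, lies in $NS_0$. By [Sd], $MW_t=NS(\mathcal X_t)/\mathrm{Triv}_t$, and the height is minus the square of the projection to $\mathrm{Triv}_t^\perp$. Hence $\langle P^\perp,P^\perp\rangle=|v|_t^2$, where $v$ is the class of $P$ in $\Lambda$. ∎

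In Kodaira dimension one, a new section imposes several conditions, and it is natural to allow a base of any dimension.

Consider a family of compact Kähler manifolds over a polydisk $S\subset\mathbb C^d$, with $q:=h^{2,0}\ge1$. Define $\Lambda$, $n$ and $V$ as before. Trivialize the holomorphic bundle with fibres $H^2(\mathcal X_t,\mathcal O)$, and let $p_v(t)\in\mathbb C^q$ be the image of $v$. Now $H_t$ has codimension $2q$. The set $\mathcal S(R)$ is the part of the Noether–Lefschetz locus given by classes of norm at most $R$.

For $L\in\mathcal L$, put
$$\mathcal H_t(L):=\bigcup_{0\ne v\in L,\ |w(v)|_t\le1}\{z\in\mathbb C^d\mid p_v(t)+dp_{w(v)}(t)z=0\}.$$
This is a locally finite union of affine subspaces. *Green's condition* [CHM] says that $dp_w(t):\mathbb C^d\to\mathbb C^q$ is surjective for some $t$ and some $w\in H_t$. By analyticity it then holds for almost all such pairs.

**Theorem (3.2).** *Suppose that $n>2q$ and that the subspaces $H_t$ are Zariski dense in the real Grassmannian. Choose $t$ uniformly in a relatively compact ball of $S$. Then $R^{n/2q}(\mathcal S(R)-t)$ converges in law to $\mathcal H_t(L)$, in the Chabauty topology on closed subsets of $\mathbb C^d$.*

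*Under Green's condition, $R^{n/2q}\operatorname{dist}(t,\mathcal S(R))$ has a limit law on $(0,\infty)$. Otherwise, and in particular if $d<q$, the limit set is almost surely empty.*

*Proof.* Let $A_R(t)$ be multiplication by $R^{-1}$ on $H_t$ and by $R^{n/2q-1}$ on its orthogonal complement.

Claim 1 remains true. Indeed, by Zariski density its hypothesis implies that all $SL(V)$-translates of $\xi$ have only non-positive weights for one fixed group $A_R(t)$. Their span is a representation of $SL(V)$, so its weights sum to zero and hence all vanish. By simplicity this representation is trivial.

Since $H_t$ is not constant, its derivative in some real coordinate direction is non-zero almost everywhere. Use that direction in place of $\partial_x$, blocks of sizes $2q$ and $n-2q$, and $\varepsilon=R^{-n/2q}$. The proofs of (2), (3), (4) and Claim 3 are then unchanged.

By (C), for almost every $L$, each non-zero $v\in L$ satisfies $|w(v)|_t\ne1$ and one of the following:

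- $dp_{w(v)}(t)$ is surjective;
- $p_v(t)$ is not in the image of $dp_{w(v)}(t)$.

Suppose that $(t_i,L_{R_i}(t_i))\to(t,L)$ for such an $L$. Formula (5) holds with $R_i^{n/2q-1}$ on the left and $dp_{w(v)}(t)z$ on the right. The compactness argument of Claim 4 shows that every limit of points of the rescaled loci lies in $\mathcal H_t(L)$.

Conversely, a point of $\mathcal H_t(L)$ is a zero of a surjective affine map coming from a vector with $|w(v)|_t<1$. By (5) and the implicit function theorem, it is a limit of points of the rescaled loci. This proves the convergence.

Almost surely $p_v(t)\ne0$ for all non-zero $v\in L$, so $0\notin\mathcal H_t(L)$. By Minkowski's theorem, some non-zero $v\in L$ has $|w(v)|_t<1$. Under Green's condition, $dp_{w(v)}(t)$ is almost surely surjective for every non-zero $v\in L$, so $\mathcal H_t(L)\ne\emptyset$. If Green's condition fails, the second alternative above always holds, and $\mathcal H_t(L)$ is empty. ∎

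**Example (3.3).** For an algebraic family of projective surfaces, the hypothesis holds when $n>2q$ and the monodromy is Zariski dense in the orthogonal group of $V$. Indeed, the Zariski closure of the $H_t$ is monodromy invariant by analytic continuation, and a non-degenerate subspace has an open orbit.

(1) Take all smooth Weierstrass surfaces over $\mathbb P^1$ with $\chi(\mathcal O)=\chi\ge3$. Here $n=12\chi-4$ and $q=\chi-1$. The members $y^2=x^3+ax+s^{6\chi-1}+bs+c$ give a morsification of a singularity with Milnor lattice $\Lambda$, so the monodromy has finite index by [Eb]. Green's condition holds by [Co]. Consider the distance from a random such surface to the nearest one with a non-zero section of canonical height at most $T$. Multiplied by $T^{(3\chi-1)/(\chi-1)}$, it has a limit law on $(0,\infty)$.

(2) For smooth surfaces of degree $e\ge4$ in $\mathbb P^3$, we have $n=e^3-4e^2+6e-3$ and $q=\binom{e-1}3$. The two conditions hold by [Be2] and [CHM]. For instance, the distance from a random quintic to the Noether–Lefschetz locus of discriminant at most $D$, multiplied by $D^{13/4}$, has a limit law on $(0,\infty)$. ∎
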